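\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\def\beq{\begin{equation}}
\def\eeq{\end{equation}}
\def\rit{\mathbb{R}}
\def\eps{\varepsilon}
\def\cA{\mathcal{A}}
\def\cD{\mathcal{D}}
\def\cP{\mathcal{P}}
\def\bL{\boldsymbol{L}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\centerline{\Large \bf Stable rolls and nonlinear saturation}
\smallskip
\centerline{\Large \bf of viscous boundary layers in the half space}

\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\subsubsection*{Abstract}

A boundary layer undergoes a Hopf bifurcation at its upper marginal stability curve. The direction of
this bifurcation has so far been found only by numerical computation, and the latest computations all
give a subcritical answer. We determine it at high Reynolds number for monotone profiles with one
inflection point. The Landau coefficient has size $\nu^{-5/6}$, and the sign of its real part is the
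sign of one explicit inviscid integral. Both signs occur, arbitrarily close in $L^\infty$ to any strictly
concave profile with an exponential tail. In the supercritical case we describe the local dynamics
completely, although there is no spectral gap: every small two or three dimensional perturbation of the
shear flow, outside a set of codimension two, converges to a traveling roll. We also construct rolls of
amplitude $\nu^{2/3}$ with a fully nonlinear critical layer, and prove Haberman's amplitude law for them.

\section{Introduction}

We study the Navier-Stokes equations above a wall,
\beq \label{NS}
\partial_t u + (u\cdot\nabla)u - \nu\Delta u + \nabla p = (-\nu U'',0), \qquad \nabla\cdot u = 0,
\qquad u|_{y=0}=0,
\eeq
near the shear flow $(U(y),0)$, for perturbations of period $2\pi/\alpha$ in $x$.

Under spectral assumptions, Bian, Grenier and Iooss \cite{BGI} showed that a traveling wave, or roll,
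bifurcates from $U$ at the upper marginal stability curve $\alpha=\alpha_+(\nu)$, and that it is stable if
the bifurcation is supercritical. Behind their work lies the question raised in \cite{BG}: can the
instability of a boundary layer stop at a small amplitude and settle on rolls? Two things are
missing to answer it.

\begin{itemize}
\item The sign of the Landau coefficient is unknown. The computations of \cite{BDG}, which revise the
numerical evidence quoted in \cite{BGI}, give a subcritical bifurcation on the upper curve for every profile
tested. To our knowledge, no boundary layer has been proved to have a stable roll.

\item The stability theorem of \cite{BGI} concerns data which have the same velocity at infinity as the
roll. This velocity is in general not that of $U$, so the theorem does not tell what happens to
a small localized perturbation of $U$. No center manifold is available, since the spectrum contains
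$(-\infty,0]$.
\end{itemize}

Shear flows are either stable or unstable for the Euler equations. We settle both points for profiles of the
second kind. We assume that $U$ is smooth and bounded, and that

\begin{itemize}
\item[(H1)] $U(0)=0$ and $U'>0$ on $[0,\infty)$,
\item[(H2)] $U''$ vanishes at exactly one point $y_*$, with $y_*>0$ and $U'''(y_*)\ne0$.
\end{itemize}
Let $c_*=U(y_*)$, $a=U'(y_*)$ and
$$
K=-\frac{U''}{U-c_*}>0 .
$$
The function $U-c_*$ is a bounded solution of $f''+Kf=0$ which changes sign. Hence the lowest
Dirichlet eigenvalue $-\alpha_*^2$ of $-\partial_y^2-K$ is negative. Its normalized eigenfunction
$\phi_*>0$ is the neutral mode of Rayleigh's equation. Our last assumption concerns the tail.
\begin{itemize}
\item[(H3)] There is $\gamma\in(0,\alpha_*)$ such that $U^{(j+1)}/U'\to(-\gamma)^j$ at infinity, for $j=1,2,3$.
\end{itemize}
The inequality $\gamma<\alpha_*$ only serves to exclude other unstable eigenvalues. We set
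$$
J=\mathrm{p.v.}\int_0^\infty\frac{K\phi_*^2}{U-c_*}\,dy,\qquad
P=\frac{\pi K(y_*)\phi_*(y_*)^2}{a}>0,\qquad S=\frac{\phi_*'(0)^2}{\sqrt{2c_*}}>0 .
$$
Here is a summary of our results. The precise statements are Theorems \ref{thlin}, \ref{thLandau},
\ref{thex}, \ref{thsat} and \ref{thHab}.

\begin{theorem}
Assume (H1), (H2), (H3) and $J\ne0$. For every small enough $\nu$, a simple pair of eigenvalues crosses the
imaginary axis at a wave number $\alpha_+(\nu)=\alpha_*+O(\sqrt\nu)$, and there is no other unstable or
neutral eigenvalue in the nonzero Fourier modes. Moreover:
\begin{itemize}
\item the Landau coefficient is equivalent to $C\nu^{-5/6}/(J+iP)$, with an explicit $C>0$. The bifurcation is
supercritical if $J<0$ and subcritical if $J>0$, and both cases occur;

\item if $J<0$ and $\alpha$ is slightly below $\alpha_+(\nu)$, every small perturbation of $U$ outside a set of
codimension two converges to one and the same roll, up to translation. This also holds for three dimensional
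perturbations;

\item rolls exist at a distance $X\sqrt\nu$ from $\alpha_+(\nu)$ for every fixed $X>0$ and small $\nu$, below
$\alpha_+$ if $J<0$ and above $\alpha_+$ if $J>0$. Their amplitude is of order $\nu^{2/3}$, with a constant given by Haberman's function.
\end{itemize}
\end{theorem}

The mechanism involves both viscous layers. The Stokes layer at the wall moves the critical
point of the neutral wave away from $y_*$, by a distance of order $\sqrt\nu$. The wave then meets a small
vorticity gradient in its critical layer, and flattens it. This effect has size
$\nu^{1/2}\nu^{-4/3}$, and it dominates all the other cubic terms.

The mathematical literature on this problem is mostly linear. Unstable and neutral viscous modes of long
wavelength are constructed in \cite{GGN,CWZ}. For plane Poiseuille flow, Li, Wang and Zhang \cite{LWZ} verify the
hypotheses of the Hopf theorem, without deciding the direction of the bifurcation. Far inside the unstable
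region, perturbations of Euler-unstable profiles reach order one \cite{GN}. Bifurcations in the presence of essential spectrum
are studied in other settings in \cite{Galdi,KS}.

Several of our ingredients are classical. The inviscid part of the dispersion relation is the Tollmien-Lin formula
\cite{DR}. Nonlinear critical layers were introduced formally in \cite{BB,Hab}. The balance between such a layer and the
wall layer appears in \cite{BSG}, and formal amplitude equations for viscous critical layers are derived in \cite{CS1,CS2}.
We also use Arnold's multiplier \cite{Arnold}, Howard's factorization \cite{Howard}, and a property of the Airy function
due to Romanov \cite{Rom}.

Let us say what is not proved. The neighborhoods in Theorem \ref{thsat} depend on $\nu$. We do not study the stability
of the rolls of Theorem \ref{thHab}. The conjecture of \cite{BG} for concave profiles is not addressed.

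Section 2 contains the estimates on the Orr-Sommerfeld equation, and section 3 the study of the marginal curve.
In section 4 we compute the Landau coefficient. Saturation is proved in section 5, and the nonlinear critical layer is
treated in section 6. The proofs of three lemmas are postponed to the Appendix.

\subsubsection*{Notations}

We write $D=\partial_y$, $\Delta_k=D^2-k^2$, and $G$ for the inverse of $\Delta_k$ with Dirichlet condition. The number
$\eta>0$ is small, and $C_\eta$ is the space of continuous functions with norm $\sup e^{\eta y}|f|$. We use
$$
\eps=\frac\nu\alpha,\qquad \ell=\Bigl(\frac\eps a\Bigr)^{1/3},\qquad \Lambda=|\log\eps|,\qquad
b=c-c_*,\qquad q=\Bigl(1+\frac y{\sqrt\eps}\Bigr)^{-4}.
$$
The critical point $y_c$ is defined by $U(y_c)=\Re c$, and $Y=(y-y_c)/\ell$. Except in section 5,
implicit constants are independent of $\eps$, and $o(1)$ refers to $\eps\to0$. By (H3), $K\asymp U'$ and $|K'|+|K''|\lesssim K$.

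\section{Preliminaries}

A perturbation with velocity $(\psi_y,-\psi_x)$ and vorticity $\omega=\Delta\psi$ satisfies
\beq \label{vort}
\omega_t+U\omega_x-U''\psi_x-\nu\Delta\omega=\psi_x\omega_y-\psi_y\omega_x .
\eeq
The modes $\phi(y)e^{i\alpha(x-ct)}$, with eigenvalue $\lambda=-i\alpha c$, lead to the Orr-Sommerfeld problem
\beq \label{OS}
\cA\omega=U''\phi+f,\qquad \omega=\Delta_k\phi,\qquad \phi(0)=\phi'(0)=0,\qquad \cA=U-c+i\eps\Delta_k,
\eeq
with $k=\alpha$ and $f=0$. We treat $k$ and $\eps$ as independent parameters.

\subsection{The operator $\cA$}

The local size of $\cA$ and its local length scale are
$$
M=|U-c|+|\eps k^2|+|\eps U'^2|^{1/3},\qquad d=(|\eps|/M)^{1/2}.
$$
We need three regimes, with $\eps$ small in each of them:
\begin{itemize}
\item[(I)] $\eps>0$, $\Im c\ge0$ and $k\ge k_0$, where $k_0\in(\gamma,\alpha_*)$ is fixed;
\item[(II)] $\eps>0$, $\Im c\ge0$, $c$ is close to $c_*$ and $k\ge\alpha_*/2$;
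\item[(III)] $c$, $k$, $\eps$ are complex and $|b|+|k^2-\alpha_*^2|+|\arg\eps|\lesssim|\eps|^{1/2}$.
\end{itemize}
A bounded weight $w>0$, which may depend on the parameters, is called admissible if there are $C$, $N$, $\gamma_1$
such that, for each $\varrho\ge1$ and $\eps$ small,
$$
w(z)\le C\varrho^Ne^{\gamma_1|z-y|}w(y)\qquad\hbox{when }|z-y|\le\varrho\,d(y).
$$
In regime (I) we require $\gamma_1<k_0$. The weights $U'$ and $(1+y/d(0))^{-N}$ are admissible. In regimes (II) and (III), so are
$e^{-\eta y}$, the powers of $M$, and sums and products of all these.

\begin{lemma} \label{lemA}
(i) If $w$ is admissible and $f$ is continuous with $|f|\le w$, then $\cA\rho=f$, $\rho(0)=0$ has a unique
bounded solution $\rho=Rf$, and
$$
|\rho|+d|\rho'|\lesssim w/M .
$$
(ii) There is a unique bounded solution $\Omega$ of $\cA\Omega=0$ with $\int\Omega e^{-ky}dy=1$. With $d_0=d(0)$, for every $N$,
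$$
|\Omega|+d_0|\Omega'|\lesssim d_0^{-1}(1+y/d_0)^{-N}.
$$
In regimes (II) and (III) the right side may be multiplied by $e^{-2\eta y}$. If $c\to c_*$ and $k$ is bounded, then
$\sqrt\eps\,\Omega(\sqrt\eps s)\to\kappa e^{-\kappa s}$, where $\kappa=e^{-i\pi/4}\sqrt{c_*}$.
\end{lemma}

The operator $R$ is symmetric for the pairing $\int fg$. Both $R$ and $\Omega$ are holomorphic in the parameters in regime (III). The
profile of the linear critical layer is
$$
h(Y)=i\int_0^\infty e^{-i\tau Y-\tau^3/3}\,d\tau,\qquad (Y+i\partial_Y^2)h=1 .
$$

\begin{lemma} \label{lemB}
In regimes (II) and (III), let $c\to c_*$ with $k$ bounded, and let $f\to f_*$, $g\to g_*$ in $C_\eta$.
\begin{itemize}
\item[(i)] $Rf\to f_*/(U-c_*)$ at every $y\ne0,y_*$.
\item[(ii)] If $b=O(\sqrt\eps)$, then $a\ell\,Rf\to f_*(y_*)h(Y)$ in $C^1_{loc}$ of the variable $Y$.
\item[(iii)] If $f'$ and $g'$ are bounded in $C_\eta$, then
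$$
\int gRf\to\mathrm{p.v.}\int\frac{f_*g_*}{U-c_*}+\frac{i\pi}a(f_*g_*)(y_*).
$$
\end{itemize}
\end{lemma}

These lemmas are proved in Appendix \ref{appA} and \ref{appB}.

\subsection{The Orr-Sommerfeld operator}

The condition $\phi'(0)=0$ means $\int\omega e^{-ky}=0$. With $\cP\rho=\rho-\Omega\int\rho e^{-ky}$, problem (\ref{OS}) reads
\beq \label{T}
\phi=T\phi+G\cP Rf,\qquad T\phi=G\cP R(U''\phi).
\eeq
Assume that we are in regime (II) or (III) and that $|b|\le|\eps|^{\iota}$, where $\iota=1/1200$. Since $U''(y_*)=0$, we have
$|U''|\lesssim(M+|b|)e^{-2\eta y}$. Hence
\beq \label{RU}
|R(U''\phi)|\lesssim(1+|b|/M)e^{-2\eta y}\|\phi\|_\infty .
\eeq
As $|b|\Lambda\to0$, the right side is bounded in $L^1$, and
\beq \label{Tbound}
|kT\phi|+|(T\phi)'|\lesssim e^{-2\eta y}\|\phi\|_\infty .
\eeq
Thus the operators $T$ send the unit ball of $C_\eta$ into a fixed compact set. By Lemma \ref{lemB}(i), and since
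$G\Omega=O(\sqrt\eps)$,
\beq \label{Tlim}
T\phi\to-G(K\phi_\infty)\qquad\hbox{if }\phi\to\phi_\infty\hbox{ in }C_\eta\hbox{ and }k\hbox{ converges}.
\eeq
A contradiction argument then shows that $(I-T)^{-1}$ is uniformly bounded for real $k\ge3\alpha_*/2$. It also shows that, for $k$ close to
$\alpha_*$, the bordered problem
\beq \label{bord}
\phi=T\phi+\cD\,G\phi_*,\qquad\int\phi\phi_*=1
\eeq
has a unique solution $(\phi,\cD)$, and that its inhomogeneous version has a uniformly bounded inverse. Indeed the limit problem
$(\Delta_{\alpha_*}+K)\phi=\cD\phi_*$, $\int\phi\phi_*=0$ has only the zero solution. The eigenvalues $c$ are the zeros of $\cD$, and they are
geometrically simple.

When $k\to\alpha_*$, we have $\phi\to\phi_*$ in $C_\eta$, with $\phi'$ bounded in $C_\eta$. Applying $\cA$ to $K\phi$ gives
\beq \label{xi}
\omega=-K\phi+\xi+\sigma_0\Omega+\cD\phi_*,\qquad \xi=R\bigl[-bK\phi+i\eps\Delta_k(K\phi)\bigr].
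\eeq
Here $\sigma_0=-\int R(U''\phi)e^{-ky}\to\int K\phi_*e^{-\alpha_*y}=\phi_*'(0)$. By (\ref{RU}),
\beq \label{DK}
|\Delta_k(K\phi)|\lesssim e^{-\eta y}\bigl(1+|b|/M+|\eps|^{-1/2}|q|\bigr).
\eeq

\section{The upper marginal stability curve}

\begin{lemma} \label{lemD}
If $|b|\le|\eps|^\iota$ and $k\to\alpha_*$, in regime (II) or (III), then
\beq \label{disp}
-\cD=k^2-\alpha_*^2-(J+iP+o(1))\,b+(1+i+o(1))S\sqrt\eps .
\eeq
\end{lemma}

\begin{proof}
We integrate (\ref{xi}) against $\phi_*$. Since $\int\phi_*(\omega+K\phi)=\alpha_*^2-k^2$, we get
$$
-\cD=k^2-\alpha_*^2+\int\phi_*\xi+\sigma_0\int\phi_*\Omega .
$$
The last term is equivalent to $\phi_*'(0)^2\sqrt\eps/\kappa=(1+i)S\sqrt\eps$. By symmetry of $R$,
$$
\int\phi_*\xi=-b\int K\phi\,R\phi_*+i\eps\int\Delta_k(K\phi)R\phi_* .
$$
The first integral tends to $J+iP$ by Lemma \ref{lemB}(iii). The second term is $O(\eps^{2/3})$ by (\ref{DK}).
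\end{proof}

The next lemma, proved in Appendix \ref{appC}, excludes all the other eigenvalues.

\begin{lemma} \label{lemC}
Fix $C_0$. If $\eps>0$ is small, $k^2\ge\alpha_*^2-C_0\sqrt\eps$, and $c$ is an eigenvalue with $\Im c\ge0$, then $|b|\le\eps^\iota$.
\end{lemma}

\begin{theorem} \label{thlin}
Let $C_0$ be large and $\eps$ small. For $|k^2-\alpha_*^2|\le C_0\sqrt\eps$, problem (\ref{OS}) has an algebraically simple eigenvalue
\beq \label{cexp}
c=c_*+\frac{k^2-\alpha_*^2+(1+i)S\sqrt\eps}{J+iP}+o(\sqrt\eps).
\eeq
Its imaginary part is strictly decreasing in $k$, both at fixed $\eps$ and along $\eps=\nu/k$. There is no other eigenvalue with
$\Im c\ge0$ for any $k^2\ge\alpha_*^2-C_0\sqrt\eps$. The marginal wave number and speed satisfy
$$
\alpha_+^2=\alpha_*^2+\Bigl(\frac JP-1\Bigr)S\sqrt\eps+o(\sqrt\eps),\qquad c=c_*+\frac SP\sqrt\eps+o(\sqrt\eps).
$$
\end{theorem}

\begin{proof}
By (\ref{disp}) and Rouch\'e's theorem, $\cD$ has exactly one zero in a large disk $|b|\le C_1\sqrt\eps$. It satisfies (\ref{cexp}), also for complex
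$k$ and $\eps$ in regime (III). Cauchy's estimates give $\partial c/\partial(k^2)=(J+iP)^{-1}+o(1)$, at fixed $\eps$ or at fixed $\nu$. This gives the monotonicity,
and the values at $\Im c=0$ follow from (\ref{cexp}).

Consider any eigenvalue with $\Im c\ge0$. By Lemma \ref{lemC}, $|b|\le\eps^\iota$. By (\ref{Tbound}) and (\ref{Tlim}), $k$ is bounded and each of its limit
values is such that $\Delta_k+K$ has a kernel. Hence $k\to\alpha_*$. Then (\ref{disp}) and $\Im b\ge0$ force $k^2-\alpha_*^2\le C_0\sqrt\eps$ and $|b|\le C_1\sqrt\eps$.

It remains to prove algebraic simplicity. The transposed eigenfunction $\phi^\dagger$ satisfies
$\Delta_k\cA\phi^\dagger=U''\phi^\dagger$ and $\phi^\dagger(0)=D\phi^\dagger(0)=0$. Let $\vartheta=\cA\phi^\dagger$, normalized in $C_\eta$. Then
$$
\phi^\dagger=R\vartheta,\qquad\vartheta=G(U''\phi^\dagger)+\vartheta(0)e^{-ky},\qquad\int\vartheta\,\Omega=0,
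$$
the last identity being Green's formula. Since $b=O(\sqrt\eps)$, we have $|U''\phi^\dagger|\lesssim e^{-2\eta y}$. Therefore $\vartheta(0)=O(\sqrt\eps)$, and
$\vartheta$, $\vartheta'$ are bounded in $C_{2\eta}$. Every limit of $\vartheta$ solves $\vartheta=-G(K\vartheta)$, so we may normalize so that $\vartheta\to\phi_*$.

In (\ref{xi}) we have $|\xi|\lesssim\sqrt\eps e^{-\eta y}/M$, hence $\int\phi^\dagger\xi=O(\sqrt\eps/\ell)$. Moreover $|\vartheta|\lesssim y+\sqrt\eps$, so that
$|\phi^\dagger|\lesssim(y+\sqrt\eps)/M$ by Lemma \ref{lemA}, and $\int\phi^\dagger\Omega\to0$. Lemma \ref{lemB}(iii) now gives
\beq \label{pair}
\int\phi^\dagger\omega\to-(J+iP)\ne0 ,
\eeq
which excludes a Jordan block.
\end{proof}

\section{Study of the bifurcation}

\subsection{The Landau coefficient}

Let $\alpha=\alpha_+(\nu)$. The Landau coefficient $\Gamma$ is defined by inserting
$$
\psi=\bigl(A\phi e^{i\alpha x}+A^2\phi_2e^{2i\alpha x}+c.c.\bigr)+|A|^2\psi_0+\dots,\qquad\dot A=\lambda A+\Gamma|A|^2A
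$$
in (\ref{vort}). It is the number called $b-c$ in \cite{BGI}, and the bifurcation is supercritical if $\Re\Gamma<0$.

At second order, the mean velocity $u_0=\psi_0'$ and the mean vorticity $\omega_0=u_0'$ satisfy
$$
\omega_0'=\frac2\eps\,\Im(\phi\bar\omega),\qquad\omega_0(\infty)=0,\qquad u_0(0)=0 .
$$
The pair $(\phi_2,\omega_2)$ solves (\ref{OS}) with parameters $(2\alpha,\eps/2)$ and source $f_2=(\phi\omega'-\phi'\omega)/2$. The solvability condition at
third order is
\beq \label{Gam}
\Gamma\int\phi^\dagger\omega=-i\alpha\int\phi^\dagger\Bigl[u_0\omega-\phi\omega_0'-\phi_2'\bar\omega-2\phi_2\bar\omega'+2\bar\phi'\omega_2+\bar\phi\omega_2'\Bigr].
\eeq

\begin{theorem} \label{thLandau}
As $\nu\to0$,
$$
\Gamma=\frac{2I_0\,\alpha_*S\,\phi_*(y_*)^2a^{-2/3}+o(1)}{J+iP}\,\Bigl(\frac{\alpha_*}\nu\Bigr)^{5/6},\qquad I_0=\int_0^\infty e^{-2\tau^3/3}d\tau .
$$
In particular, if $J\ne0$ and $\nu$ is small, $\Re\Gamma$ has the sign of $J$.
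\end{theorem}

\begin{proof}
We have $b\sim S\sqrt\eps/P$, $\cD=0$ and $M\asymp\min(|y-y_c|+\ell,1)$. By Lemma \ref{lemA}, omitting a factor $e^{-\eta y}$ on each right side,
\beq \label{bounds}
\begin{gathered}
|\phi|\lesssim\min(y,1),\qquad|\phi'|\lesssim1,\qquad|\xi|\lesssim\sqrt\eps/M,\qquad|\xi'|\lesssim M^{-1/2},\\
|\Omega|+y|\Omega'|\lesssim\eps^{-1/2}q^2,\qquad|\phi^\dagger|\lesssim1/M,\qquad|D\phi^\dagger|\lesssim(\eps M)^{-1/2}.
\end{gathered}
\eeq
In the variable $Y$, we have in $C^1_{loc}$
\beq \label{prof}
a\ell\,\phi^\dagger\to\phi_*(y_*)h,\qquad\frac{a\ell}b\,\xi\to-(K\phi_*)(y_*)\,h .
\eeq
For $\xi$ we have used that $\eps\Delta_k(K\phi)=O(\eps)$ near $y_c$. Below, $K$ and $\phi_*$ are evaluated at $y_*$ in the limits.

{\it Mean flow.} The term $-K\phi$ of (\ref{xi}) does not contribute to $\Im(\phi\bar\omega)$. Hence
$|\omega_0'|\lesssim(\eps^{-1/2}M^{-1}+\eps^{-1}q)e^{-\eta y}$ and $|u_0|\lesssim\eps^{-1/2}\Lambda$. It follows that $\int\phi^\dagger u_0\omega=O(\eps^{-1/2}\Lambda^2)$.

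In $\int\phi^\dagger\phi\omega_0'$, the part of $\omega_0'$ bounded by $\eps^{-1}q$ contributes $O(1)$. The rest of the integrand is bounded by
$\eps^{-1/2}M^{-2}e^{-\eta y}$. By dominated convergence in $Y$,
$$
\int\phi^\dagger\phi\,\omega_0'\sim\frac{2bK\phi_*^4}{\eps a^2\ell}\int h\,\Im h\,dY .
$$
The Fourier transform of $h$ is supported on a half line. Thus $\int h^2=0$, and $\int h\,\Im h=\frac i2\int|h|^2=i\pi I_0$. As $bP\sim S\sqrt\eps$,
\beq \label{main}
\int\phi^\dagger\phi\,\omega_0'\sim2iI_0S\phi_*^2a^{-2/3}\eps^{-5/6}.
\eeq

{\it Second harmonic.} Omitting again the factor $e^{-\eta y}$, we have $|f_2|\lesssim M^{-1/2}+\eps^{-1/2}q$. Thus
$|Rf_2|\lesssim M^{-3/2}+\eps^{-1/2}q$, which has $L^1$ norm $O(\ell^{-1/2})$. Since $(I-T)^{-1}$ is bounded for $k=2\alpha$,
$$
|\phi_2|\lesssim\ell^{-1/2}\min(y,1),\qquad|\phi_2'|\lesssim\ell^{-1/2},\qquad|\omega_2-Rf_2|\lesssim\ell^{-1/2}(1+\eps^{-1/2}q).
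$$
We integrate the last term of (\ref{Gam}) by parts. By (\ref{bounds}), all the terms which contain $\phi_2$ or $\omega_2$ are $O(\eps^{-2/3})$, except for
$\int D\phi^\dagger\,\bar\phi\,Rf_2$.

Away from the Stokes layer, which contributes $O(1)$, this last integrand is bounded by $\eps^{-1/2}M^{-2}$. After multiplication by $\eps^{5/6}$, the integral
therefore converges to a multiple of $\int h'h_2\,dY$, where $h_2$ is the decaying solution of $(Y+\frac i2\partial_Y^2)h_2=h'$. Solving this equation by Fourier transform shows
that $h_2$, like $h'$, is a superposition of the functions $e^{-i\tau Y}$ with $\tau>0$. Hence $\int h'h_2=0$.

The theorem follows from (\ref{pair}), (\ref{Gam}) and (\ref{main}).
\end{proof}

\subsection{Both signs occur}

\begin{theorem} \label{thex}
Let $V$ be a smooth profile with $V(0)=0$, $V'>0$, $V''<0$ and $V^{(j+1)}/V'\to(-\gamma)^j$ for $j=1,2,3$ and some $\gamma>0$, for instance $V=1-e^{-y}$.
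Then $V$ is a uniform limit of profiles which satisfy (H1), (H2), (H3) and $J<0$. It is also a uniform limit of such profiles with $J>0$.
\end{theorem}

\begin{proof}
Let $s=\pm1$ and let $H$ be large. Let $\rho\ge0$ be a fixed smooth function with integral $V'(0)/2$, supported in $(-2,-1)$ if $s=1$ and in $(1,2)$ if $s=-1$.
Let $\chi$ be smooth, with the sign of its argument, $\chi'(0)>0$, and $\chi=1$ near $+\infty$. For small $w>0$ we define $U$ by $U(0)=0$, $U'(\infty)=0$ and
$$
U''(y)=V''(y)\chi(z)+sw^{-1}\rho(z),\qquad z=y/w-H .
$$
Then (H1) and (H2) hold with $y_*=wH$. Moreover $U'=V'$ for $y\ge Cw$, and $U-V=O(w)$.

In the variable $z$, the function $(U-c_*)/w$ converges locally in $C^\infty$ to the increasing function $W$ such that $W''=s\rho$, $W(0)=0$ and
$W'(+\infty)=V'(0)$. The potential $w^2K$ converges to $K_0=-s\rho/W\ge0$, uniformly on $[-H,\infty)$ and in $C^1$ near $z=0$. The function $K_0$
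does not depend on $H$. For $H$ large, $-\partial_z^2-K_0$ therefore has a negative Dirichlet eigenvalue on $(-H,\infty)$, with a normalized ground state $\phi_0>0$.

Hence $w\alpha_*$ has a positive limit, which gives (H3), and $w^3J\to\int K_0\phi_0^2/W\,dz$. On the support of $K_0$, the function $W$ has the sign of $-s$.
\end{proof}

The sign of $J$ persists under small compactly supported perturbations of $U$ in $C^4$.

\section{Nonlinear saturation}

In this section $J<0$, and $\nu$ is fixed and small, so that $\Re\Gamma<0$. Constants may depend on $\nu$, but not on $\alpha$ near $\alpha_+$.
We work in dimension two, or in dimension three with any fixed period in the spanwise variable.

\subsection{Setup}

We write the perturbation as $m(t,y)+v$, where $m$ is its horizontal average. Let $\mathcal H$ be the space of divergence free fields, tangent to the wall and of
zero horizontal average, such that $e^{\eta y}v\in L^2$. Equation (\ref{NS}) becomes
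\beq \label{vm}
v_t=\bL v+B(v,v)+B_0(m,v),\qquad m_t=\nu m''+F(v,v),\qquad m|_{y=0}=0 .
\eeq
Here $\bL$ is the linearized operator. The terms $B(v,v)$ and $B_0(m,v)$ are the projections on $\mathcal H$ of $-(v\cdot\nabla)v$ and of $-(m\cdot\nabla)v-v^ym'$.
The term $F(v,v)$ is the horizontal average of $-\partial_y(v^yv^h)$, where $v^h$ is the horizontal part of $v$. The forms $B$ and $F$ are taken symmetric.

Since the horizontal wave numbers are bounded away from zero, the Leray projector and the Stokes resolvent remain bounded with the weight $e^{\eta y}$ for small $\eta$
(compare \cite[section 2]{BGI}). Thus $\bL$ is sectorial. It is a relatively compact perturbation of the Oseen operator with velocity $U(\infty)$, whose
spectrum on $\mathcal H$ lies in some half plane $\Re z\le-C^{-1}$.

Take $\alpha=\alpha_+$. For a horizontal wave vector $(n\alpha,\beta)$ with $n\ne0$, the normal velocity of an eigenvector solves (\ref{OS}) with
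$k^2=n^2\alpha^2+\beta^2$ and $\nu/(|n|\alpha)$ in place of $\eps$. If the normal velocity vanishes, the normal vorticity is a Dirichlet solution of $\cA\rho=0$.
The modes $n=0$, $\beta\ne0$ solve a triangular system of Stokes and heat equations, and are damped. By Theorem \ref{thlin}, the only spectrum in $\Re z\ge0$ is therefore a simple pair.

Consequently there is $\sigma>0$ such that, for $\alpha$ near $\alpha_+$, the spectrum of $\bL$ in $\Re z\ge-3\sigma$ consists of two simple eigenvalues $\lambda=\mu+i\varpi$ and $\bar\lambda$.
We have $\mu>0$ for $\alpha<\alpha_+$. Let $\zeta$ be the velocity field of $\phi e^{i\alpha x}$. Let $\zeta^\dagger\in L^2$ be the adjoint eigenvector, with
$\langle\zeta,\zeta^\dagger\rangle=1$, and let $Q$ be the complementary spectral projection.

Let $\mathcal X=(\mathcal H,D(\bL))_{7/8,2}$, with norm $\|\cdot\|$. It embeds in $e^{-\eta y}(H^1\cap L^\infty)$, and
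$$
\|e^{t\bL}Q\|_{\mathcal H\to\mathcal X}\lesssim t^{-7/8}e^{-2\sigma t}.
$$
For the mean flow we use the two norms $\|m\|=\|m\|_{W^{1,\infty}}$ and $|m|=\|e^{-\eta y}m\|_{W^{1,\infty}}$. The map $B$ is bounded from $\mathcal X\times\mathcal X$ to
$\mathcal H$, and $F$ is bounded from $\mathcal X\times\mathcal X$ to $e^{-2\eta y}L^2$. Decreasing $\eta$, we may assume $e^{2\eta y}\zeta\in H^1$. Then
$$
\|B_0(m,v)\|_{\mathcal H}\lesssim\|m\|\,\|v\|,\qquad|\langle B_0(m,v),\zeta^\dagger\rangle|\lesssim|m|\,\|v\|,\qquad\|B_0(m,\zeta)\|_{\mathcal H}\lesssim|m| .
$$
For $t\ge1$, the Dirichlet heat kernel is bounded by $Cyy't^{-3/2}e^{-(y-y')^2/4\nu t}$, and its $y$ derivative by $C(1+y')^2t^{-3/2}$. With $\|F\|=\|e^{2\eta y}F\|_{L^2}$, this gives
\beq \label{heat}
|e^{\nu tD^2}F|\lesssim\min(t^{-3/4},t^{-3/2})\|F\|,\qquad\Bigl\|\int_0^\infty e^{\nu sD^2}F(s)\,ds\Bigr\|\lesssim\sup_s\|F(s)\| .
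\eeq
Moreover $\|e^{\nu tD^2}m\|\lesssim\|m\|$ and $|e^{\nu tD^2}m|\lesssim t^{-1/2}\|m\|$ if $m(0)=0$. Local well-posedness of (\ref{vm}) is standard \cite{Henry}.

\begin{theorem} \label{thsat}
There is $\delta>0$ such that the following holds for all $\alpha<\alpha_+$ close enough to $\alpha_+$. There is a two dimensional traveling wave $u_\alpha$ of (\ref{NS}),
whose profile is
$$
u_\alpha=(U,0)+r_\alpha(\zeta+\bar\zeta)+O(\mu),\qquad r_\alpha^2\sim\mu/|\Re\Gamma|\quad\hbox{as }\alpha\to\alpha_+ .
$$
If $\|v(0)\|+\|m(0)\|\le\delta$, the solution is global and remains small, and one of two things happens:
\begin{itemize}
\item either $\|v(t)\|\lesssim e^{-\sigma t}$. For given $Qv(0)$ and $m(0)$, this occurs for at most one value of $\langle v(0),\zeta^\dagger\rangle\in\mathbb C$;
\item or there is a shift $x_0(t)$ such that $u(t)-u_\alpha(x-x_0(t),y)\to0$ as $t\to\infty$, uniformly on each strip $0\le y\le y_0$.
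\end{itemize}
\end{theorem}

No decay of $m(0)$ is required. Convergence cannot be uniform in $y$ in general, since the heat equation preserves the velocity at infinity.

\subsection{The amplitude equation}

Let $\Xi=\zeta+\bar\zeta$ and $\partial=\alpha^{-1}\partial_x$. When $\langle v,\zeta^\dagger\rangle=re^{i\theta}\ne0$, we write $v=re^{\theta\partial}V$ with $V=\Xi+W$ and $W=QW$. Then
(\ref{vm}) becomes $\dot\theta=\varpi+\Im n$ and
\beq \label{red}
\begin{aligned}
\dot r&=r(\mu+\Re n),\qquad n=\langle rB(V,V)+B_0(m,V),\zeta^\dagger\rangle,\\
W_t&=\tilde\bL W+Q\bigl[rB(V,V)+B_0(m,V)\bigr]-(\Re n+\Im n\,\partial)W,\\
m_t&=\nu m''+r^2F(V,V),
\end{aligned}
\eeq
where $\tilde\bL=\bL-\mu-\varpi\partial$. On the range of $Q$, the semigroup of $\tilde\bL$ obeys the same bound as that of $\bL$. Note that
$\langle B(\Xi,\Xi),\zeta^\dagger\rangle=0$, because $B(\Xi,\Xi)$ contains only the harmonics $\pm2$. We define
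$$
W_1=-\tilde\bL^{-1}QB(\Xi,\Xi),\qquad m_1=\int_0^\infty e^{\nu sD^2}F(\Xi,\Xi)\,ds,
$$
$$
\Gamma_\alpha=\langle2B(\Xi,W_1)+B_0(m_1,\Xi),\zeta^\dagger\rangle .
$$
This number is continuous in $\alpha$ and equals $\Gamma$ at $\alpha_+$. Hence $g=-\Re\Gamma_\alpha$ is bounded below by a positive constant.

A solution of (\ref{red}) is called entire if it is defined for all real $t$, if $W$ is bounded, and if $W$ and $m$ are given by Duhamel's formula starting from $-\infty$.

\begin{lemma} \label{lemQ}
Let $\rho$ be small and $0\le\mu\le\rho$. Consider a solution of (\ref{red}) with $r^2\le\rho$ on $[t_0,t]$, $\|W(t_0)\|\le1$ and $\|m(t_0)\|\le\rho^2$.
Then $\|W\|\lesssim1$, $\|m\|\lesssim\rho$ and $|n|\lesssim\sqrt\rho$ on $[t_0,t]$. If $t-t_0\ge\rho^{-1/4}$, then
$$
W(t)=r(t)W_1+O(\rho),\qquad n(t)=\Gamma_\alpha r(t)^2+O(\rho^{9/8}).
$$
The same conclusions hold at all times for entire solutions with $r^2\le\rho$ and $\|W\|\lesssim1$.
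\end{lemma}

\begin{proof}
As long as $\|W\|\lesssim1$, (\ref{heat}) gives $\|m\|\lesssim\rho$, and so $|n|\lesssim\sqrt\rho$. Duhamel's formula then gives
$\|W(s)\|\lesssim e^{-\sigma(s-t_0)}+\sqrt\rho$, which closes the bootstrap.

Let $\tau=\rho^{-1/4}/2$. On $[t-\tau,t]$ we have $\|W\|\lesssim\sqrt\rho$, hence $|n|\lesssim\rho$ and $|r(s)-r(t)|\lesssim\rho^{3/2}(t-s)$. On this interval the source
term of the equation for $W$ is $r(t)QB(\Xi,\Xi)+O(\rho)$, which gives the expansion of $W$. The source term for $m$ is $r(t)^2F(\Xi,\Xi)+O(\rho^{3/2})$ there. By (\ref{heat}),
earlier times contribute $O(\rho\tau^{-1/2})$ to $|m(t)|$. Therefore $|m(t)-r(t)^2m_1|\lesssim\rho^{9/8}$. We insert these expansions in the definition of $n$.
\end{proof}

\begin{lemma} \label{lemU}
For small $\mu>0$, there is at most one entire solution with $\|W\|\lesssim1$ and $r^2=(1+O(\mu^{1/8}))\mu/g$.
\end{lemma}

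\begin{proof}
By Lemma \ref{lemQ}, such solutions satisfy $W=rW_1+O(\mu)$, $\|m\|\lesssim\mu$ and $|n|\lesssim\mu$. We denote by $[\,\cdot\,]$ the difference between two of them, and we set
$E=\sup_t|[r]|$. Duhamel's formula gives, uniformly in time,
$$
\|[W]\|\lesssim E,\qquad\|[m]\|+|[n]|\lesssim\sqrt\mu\,E,\qquad|[\dot r]|\lesssim\mu E .
$$
Using these bounds once more in the equation for $W$, we find $[W]=[r]W_1+O(\sqrt\mu E)$.

Next, $[r^2F(V,V)]=[r^2]F(\Xi,\Xi)+O(\mu E)$, and
$$
|[r^2](t-s)-[r^2](t)|\lesssim\sqrt\mu\,E\min(1,\mu s).
$$
Since $\int_1^\infty s^{-3/2}\min(1,\mu s)\,ds\lesssim\sqrt\mu$, (\ref{heat}) yields $|\,[m]-[r^2]m_1|\lesssim\mu E$. Thus $[n]=\Gamma_\alpha[r^2]+O(\mu E)$, that is,
$$
\frac d{dt}[\log r]=-(2+o(1))\mu\,[\log r]+O(\mu E).
$$
As $[\log r]$ is bounded on $\rit$, we get $|[\log r]|\lesssim E$. Hence $E\lesssim\sqrt\mu E$ and $E=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thsat}}

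We fix a small $\rho_0$, and we take $\delta=\rho_0^3$ and $0<\mu\le\rho_0^2$.

{\it The exceptional solutions.} As long as $|\langle v,\zeta^\dagger\rangle|\le\|Qv\|$, we have $\|v\|\lesssim\|Qv\|$. Duhamel's formula for $Qv$ and (\ref{heat}) then give
$\|v\|\lesssim\delta e^{-\sigma t}$ and $\|m\|\lesssim\delta$. If this lasts forever, we are in the first case.

Consider two solutions with this decay and with the same $Qv(0)$ and $m(0)$. Let $E=\sup e^{\sigma t}\|[v]\|$. Then $\|[m]\|\lesssim\delta E$, and the nonlinear terms differ by
$O(\delta Ee^{-\sigma t})$. We integrate the equation for $Q[v]$ from $0$, and the equation for $\langle[v],\zeta^\dagger\rangle$ from $+\infty$. This gives $E\lesssim\delta E$, so the two solutions coincide.

{\it A global bound.} In the other case there is a time $t_0$ with $0<r(t_0)\lesssim\delta$, $\|W(t_0)\|\le1$ and $\|m(t_0)\|\lesssim\delta$. Suppose that $r^2$ reaches $\rho_0$ for the
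first time at $t_1$. Since $|\dot r/r|\lesssim\sqrt{\rho_0}$, we have $t_1-t_0\ge\rho_0^{-1/4}$. By Lemma \ref{lemQ},
$\dot r/r=\mu-g\rho_0+O(\rho_0^{9/8})<0$ at $t_1$, which is impossible. So the solution is global, and $0<r^2<\rho_0$.

{\it The limit.} Let $t_j\to\infty$. By parabolic smoothing, a subsequence of $(r,W,m)(t_j+\cdot)$ converges locally in time. The convergence of $W$ is weak in $\mathcal X$ and
strong on bounded sets, and $m$ converges locally in $C^1$. The function $n$ converges as well. Since $|e^{\nu tD^2}m(t_0)|\to0$, the limit is an entire solution. On it $r^2\le\rho_\infty$, where
$\rho_\infty=\limsup r^2$.

If $\rho_\infty>0$, we choose $t_j$ so that the limit has $r(0)^2=\rho_\infty$, and hence $\dot r(0)=0$. Lemma \ref{lemQ} gives
$|\mu-g\rho_\infty|\lesssim\max(\rho_\infty,\mu)^{9/8}$. Thus $\rho_\infty\lesssim\mu$ in all cases. We can now apply Lemma \ref{lemQ} to every limit with $\rho\asymp\mu$. This shows that the original solution satisfies, for large $t$,
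$$
\dot r/r=\mu-gr^2+O(\mu^{9/8}).
$$
Therefore $r^2=(1+O(\mu^{1/8}))\mu/g$ for large $t$.

By Lemma \ref{lemU}, all the limits coincide, and they do not depend on the initial data. The common limit is equal to its time translates, so it is stationary and $\dot\theta$ is constant on it.
This is the traveling wave $u_\alpha$. It is two dimensional, since it attracts some two dimensional solutions. \qed

\section{Rolls with a nonlinear critical layer}

We return to two dimensions and to estimates which are uniform in $\nu$. For $\delta\ge0$, Haberman's problem \cite{Hab} is
\beq \label{Hab}
Y\Theta_\theta+2\delta\sin\theta\,\Theta_Y-\Theta_{YY}=-2\sin\theta,\qquad(\theta,Y)\in\mathbb T\times\rit .
\eeq
We denote by $\langle\cdot\rangle$ the average in $\theta$. We ask that $\Theta$ be bounded, and that $\Theta_Y$ and $\Theta-\langle\Theta\rangle$ tend to $0$ as $|Y|\to\infty$. Multiplying the homogeneous equation by its solution shows that
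$\Theta$ is unique up to a constant. Existence, and continuity in $\delta$, will follow from the proof below. Haberman's function is
$$
\Phi(\delta)=\frac1{2\pi}\int\langle\Theta_Y^2\rangle\,dY=\frac1\pi\int\Im\Theta_1\,dY>0,
$$
where $\Theta_1$ is the first Fourier coefficient and the equality is the energy identity. For $\delta=0$ we have $\Theta_1=h$ and $\Phi=1$.

Moreover $\Phi(\delta)\lesssim\delta^{-3/2}$. To see this, let $\Psi=Y^2/2+2\delta\cos\theta$ and
$\chi=Y-\mathrm{sgn}(Y)\sqrt{2\Psi}\,\chi_0(\Psi/\delta)$, where $\chi_0$ vanishes below $3$ and equals $1$ above $4$. Then $\chi$ is even in $\theta$,
$Y\chi_\theta+2\delta\sin\theta\,\chi_Y=2\delta\sin\theta$, and $\iint\chi_Y^2=C\sqrt\delta$. Testing (\ref{Hab}) with $\chi$ and using the energy identity gives
$\delta\iint\Theta_Y^2=-\iint\chi_Y\Theta_Y$, whence the bound.

\begin{theorem} \label{thHab}
Assume $J\ne0$. Let $X\in\rit$ satisfy $(X+1)P/J>1$, and let $\alpha^2=\alpha_*^2+XS\sqrt{\nu/\alpha_*}$. For small $\nu$, (\ref{NS}) has a traveling wave of period $2\pi/\alpha$. Its speed and
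the stream function of its perturbation satisfy
$$
c=c_*+\frac{X+1}JS\sqrt\eps+o(\sqrt\eps),\qquad
\psi=2\delta a^{1/3}\eps^{2/3}\,\frac{\phi_*(y)}{\phi_*(y_*)}\cos\alpha(x-ct)+o(\eps^{2/3}),
$$
locally uniformly in $y$. The number $\delta=\delta(\nu)$ stays in a compact subset of $(0,\infty)$, and
$$
\Phi(\delta)\to\frac J{P(X+1)} .
$$
\end{theorem}

The marginal curve corresponds to $X=J/P-1$. The condition on $X$ thus describes its unstable side if $J<0$, and its stable side if $J>0$. In the frame of the wave, the total stream function near $y_c$ is
$a\ell^2(Y^2/2+2\delta\cos\theta+o(1))$ up to a constant. This is a row of Kelvin cat's eyes.

\begin{proof}
Let $\delta$ range over a bounded interval, and let $b$ be real and $O(\sqrt\eps)$. We set $\theta=\alpha(x-ct)$, $A=\delta a\ell^2/\phi_*(y_*)$ and $\psi=A\varphi$, where
$\varphi=\sum\phi_je^{ij\theta}$ is real and $\omega=\Delta\varphi$. For $j\ge1$, (\ref{vort}) is problem (\ref{OS}) with parameters $(j\alpha,\eps/j)$ and source
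\beq \label{fj}
f_j=\frac A{ij}\,(\varphi_\theta\omega_y-\varphi_y\omega_\theta)_j .
\eeq
The mean flow is given by $\eps\omega_0'=-A\langle\varphi_\theta\omega\rangle$, $\omega_0(\infty)=0$ and $\phi_0(0)=\phi_0'(0)=0$. We put an index $j$ on the objects attached to $(j\alpha,\eps/j)$, and write $M=M_1$.
Note that $M_j\gtrsim\max(j^{-1/3}M,\sqrt\eps)$.

We take $f=(f_j)_{j\ge1}$ as the unknown, with the norm
$$
\|f\|=\sum_jj\,z_j,\qquad z_j=\sup\frac{|f_j|}w,\qquad w=e^{-\eta y}\bigl(\ell^{7/4}M^{-1/4}+\ell^{1/4}q\bigr).
$$
Given $f$, we solve (\ref{T}) for $j\ge2$. For $j=1$ we solve (\ref{bord}) with the additional term $G\cP Rf_1$. We then compute the mean flow, and call $\mathcal N(f)$ the right side of (\ref{fj}).

{\it Step 1: estimates.} For $f=0$, the solution is given by (\ref{xi}) and satisfies (\ref{bounds}), with $\cD=O(\sqrt\eps)$. The part which is linear in $f$ is estimated by Lemma \ref{lemA}. First, $\rho_j=R_jf_j$ satisfies
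\beq \label{rho}
|\rho_j|\lesssim z_j\frac w{M_j},\qquad|\rho_j'|\lesssim z_jj^{2/3}\frac w{\sqrt{\eps M}},\qquad\|\rho_j\|_{L^1}\lesssim z_j\sqrt\eps\Lambda .
\eeq
Omitting a factor $e^{-\eta y}$, the resulting contribution to $j|\phi_j|+|\phi_j'|$ is $O(z_j\sqrt\eps\Lambda)$, and so is the contribution to $\cD$. By (\ref{RU}), the contribution to
$R_j(U''\phi_j)$ is $O(z_j\sqrt\eps\Lambda/j)$, with a derivative which is $O(z_j\Lambda)$.

The coefficient of $\Omega_j$ is the integral of these vorticities against $e^{-j\alpha y}$. It is therefore $O(z_j\ell^{1/4}/(jM_j(0)))$. Hence the wall term, and $y$ times its derivative, are
$O(z_j\ell^{1/4}\eps^{-1/2}q^2)$.

In $\langle\varphi_\theta\omega\rangle$, the leading term $-\langle\varphi_\theta K\varphi\rangle$ vanishes. Thus, for bounded $f$,
$$
|\omega_0'|\lesssim e^{-\eta y}\bigl(\ell^{1/2}\Lambda+\ell^{1/2}M^{-1}+\ell^{-1}q\bigr),\qquad|\phi_0'|\lesssim\ell^{1/2}\Lambda .
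$$

We insert these bounds in (\ref{fj}). The factor $1/j$ cancels the weight $j$ of the norm, so that we only have to multiply absolutely convergent Fourier series. We use $A\lesssim\ell^2$,
$\sum j|\phi_j|\lesssim\min(y,1)$ and $\sum|\phi_j'|\lesssim1$. There are three kinds of small terms.
\begin{itemize}
\item The terms coming from $-K\varphi$, $R_j(U''\phi_j)$, $\cD\phi_*$, and from $\xi$ in $\varphi_y\omega_\theta$, are $O(\ell^2\Lambda e^{-\eta y})=o(w)$.
\item The terms coming from the wall correctors are $O(\ell^{1/2}qe^{-\eta y})=o(w)$.
\item The term $A\varphi_y\rho_\theta$ is $O(Aw/\sqrt\eps)=O(\ell^{1/2}w)$.
\end{itemize}
In the remaining terms we replace $\varphi$ by $\varphi_*=2\phi_*\cos\theta$, with a relative error $o(1)$. Let $Z$ be the real function with Fourier coefficients
$$
Z_1=\xi+\rho_1,\qquad Z_j=\rho_j\quad(j\ge2),\qquad\eps Z_0'=-A\langle\partial_\theta\varphi_*\,Z\rangle ,
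$$
where $\xi$ is taken at $f=0$. We have shown that
\beq \label{N}
\mathcal N(f)_j=\frac A{ij}(\partial_\theta\varphi_*\,Z_y)_j+\mathcal R(f)_j=:(f^0+\mathcal Vf+\mathcal R(f))_j .
\eeq
Here $\|f^0\|\lesssim1$ and $\mathcal V$ is linear. The remainder $\mathcal R$ is a polynomial of degree at most three in $f$, whose norm and Lipschitz constant are $o(1)$ on bounded sets.

{\it Step 2: inversion of $I-\mathcal V$.} We have $A/\sqrt{\eps M}\lesssim(\ell/M)^{1/2}$. By (\ref{rho}), $\mathcal V$ is therefore bounded, and it gains a factor $(\ell/M)^{1/2}$ in space and a factor $j^{-1/3}$ in frequency.

Suppose that $\|f\|=1$ and $\|f-\mathcal Vf\|\to0$ along a sequence $\eps\to0$. Because of these gains, a fixed part of the norm is carried by bounded $j$ and bounded $Y$. On such sets the functions
$\ell\eps^{-1/2}\rho_j$ are bounded in $C^2$ of the variable $Y$. Hence $\ell\eps^{-1/2}Z$, built without $\xi$ and with $Z_0(y_c)=0$, has a nonconstant limit along a subsequence. This limit solves the homogeneous version of (\ref{Hab}).
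By (\ref{rho}), its nonzero modes and the derivative of its mean are $O(|Y|^{-5/4})$, and its $Y$ derivative is $O(|Y|^{-3/4})$. This contradicts uniqueness.

So $I-\mathcal V$ is bounded below, uniformly in $\delta$. By continuity from $\delta=0$ it is invertible. The contraction principle gives a bounded solution of $f=\mathcal N(f)$, which is continuous in $(b,\delta)$.

{\it Step 3: the dispersion relation.} By the same compactness and by (\ref{prof}),
$$
Z=-\frac{(K\phi_*)(y_*)}{a\ell}\bigl(b\,\Theta+o(\sqrt\eps)\bigr)
$$
locally in $Y$ and up to a constant, where $\Theta$ solves (\ref{Hab}). This proves in particular that $\Theta$ exists. The bounds (\ref{rho}) pass to the limit, and they show that $\Theta_1-h$ is integrable and that $\Phi$ is continuous.

The symmetry $(\theta,Y,\Theta)\to(-\theta,-Y,-\Theta)$ shows that $\Re\Theta_1$ is odd. Hence $\int(\Theta_1-h)\,dY=i\pi(\Phi-1)$. In the proof of Lemma \ref{lemD}, the only new term which is not $o(\sqrt\eps)$ is
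$$
\int\phi_*\rho_1=-ibP(\Phi(\delta)-1)+o(\sqrt\eps),
$$
evaluated by dominated convergence. Writing $b=\beta S\sqrt\eps$, we obtain
$$
-\frac{\cD}{S\sqrt\eps}=X+1-\beta J+i\bigl(1-\beta P\Phi(\delta)\bigr)+o(1).
$$
The real part changes sign when $\beta$ crosses $(X+1)/J$. For $\beta$ near this value, the imaginary part is negative at $\delta=0$ and positive for large $\delta$. The Poincar\'e-Miranda theorem gives a zero of $\cD$.
The corresponding $\psi$ is a solution of (\ref{vort}) with the no-slip condition, and it is smooth by elliptic regularity.
\end{proof}

\section{Appendix}

\subsection{Proof of Lemma \ref{lemA}} \label{appA}

(i) We prove the bound on intervals $[0,y_1]$ with Dirichlet conditions, uniformly in $y_1$. Existence follows by the Fredholm alternative and by letting $y_1\to\infty$. The same argument, with $w=1$, gives uniqueness
on the half line.

If the bound fails, there is a sequence with $\eps\to0$ and $\sup M|\rho|/w\to\infty$. Let $y_n$ be a point where half of this supremum is attained, and let $d_n=d(y_n)$. The function
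$\tilde\rho(s)=\rho(y_n+d_ns)/\rho(y_n)$ satisfies
$$
\tilde\rho''=ip_n\tilde\rho+o(1),\qquad p_n(s)=\frac{U(y_n+d_ns)-c-i\eps k^2}{M(y_n)},
$$
up to a factor $1+o(1)$ in regime (III). The quotient $M(y_n+d_ns)/M(y_n)$ is comparable to $|p_n|+|p_n'|^{2/3}$. Along a subsequence we get a solution of $\tilde\rho''=ip\tilde\rho$ with $\tilde\rho(0)=1$ and $\Im p\le0$.
It is defined on an interval and vanishes at the finite end points. Moreover
\beq \label{convex}
(|\tilde\rho|^2)''=2|\tilde\rho'|^2-2\,\Im p\,|\tilde\rho|^2\ge0 .
\eeq

If $d_n\to0$, then $p=p_0+p_1s$ with $p_1\ge0$ and $(p_0,p_1)\ne0$, and $\tilde\rho$ grows at most polynomially. The solutions of this equation are exponentials or Airy functions, and at each infinite end they either decay or grow faster than any power.
So $\tilde\rho$ tends to $0$ at both ends, which contradicts (\ref{convex}).

Otherwise we are in regime (I), $k$ is bounded, and $M(y_n)\asymp\eps\lesssim M$. In the original length scale, the limit satisfies $|\tilde\rho|''\ge k^2|\tilde\rho|$ and grows more slowly than $e^{k|y|}$, because $\gamma_1<k_0$. It vanishes by the maximum principle,
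again a contradiction.

The bound on $\rho'$ follows from the equation on intervals of length $d$.

(ii) Let $\chi$ be a cutoff at scale $d_0$ with $\chi(0)=1$, and let $\Omega_0=\chi-R\cA\chi$. We apply (i) with $w=M(0)(1+y/d_0)^{-N}$, multiplied by $e^{-2\eta y}$ in regimes (II) and (III).
Since $d_0\lesssim\eps^{1/3}$, we have $M(0)/M\lesssim(1+y/d_0)^3$. So $\Omega_0$ and $d_0\Omega_0'$ decay like any power of $1+y/d_0$.

It remains to prove that $|\int\Omega_0e^{-ky}|\gtrsim d_0$. We rescale by $d_0$ and take a limit. We must then show that $\int_0^\infty\tilde\rho\,e^{-\tilde ks}ds\ne0$, where $\tilde k\in[0,1]$ and $\tilde\rho$ is the decaying solution of
$\tilde\rho''=i(p_0+p_1s)\tilde\rho$.

If $p_1=0$, then $\tilde\rho$ is an exponential and this is clear. This case also gives the stated limit of $\Omega$. If $p_1>0$, we rescale so that $p_1=1$. Then $\tilde\rho$ is a multiple of $A_0'(p_0+s)$, where
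$$
A_0(z)=\int_{e^{i\pi/6}z}^\infty\mathrm{Ai}(t)\,dt .
$$
It is known that $A_0$ has no zero in $\Im z\le0$, and that $\Re(A_0'/A_0)\le-1/3$ there (\cite{Rom}, see also \cite[Lemma 8.1]{CLWZ}). Hence $|A_0(p_0+s)|\le e^{-s/3}|A_0(p_0)|$, and
$$
\int_0^\infty A_0'(p_0+s)e^{-\tilde ks}ds=-A_0(p_0)+\tilde k\int_0^\infty A_0(p_0+s)e^{-\tilde ks}ds\ne0 .
$$

\subsection{Proof of Lemma \ref{lemB}} \label{appB}

For (i) and (ii), we rescale around $y$, respectively around $y_c$. By Lemma \ref{lemA} the limits are bounded solutions of the limit equations, and we have just seen that such solutions are unique.

For (iii), let $a_c=U'(y_c)$ and
$$
H(y)=i\int_0^\infty\exp\Bigl(-i\tau a_c(y-y_c)-\tau\,\Im c-\eps a_c^2\tau^3/3\Bigr)d\tau .
$$
Then $(a_c(y-y_c)-i\Im c+i\eps D^2)H=1$. Near $y_*$ we have $|H|\lesssim1/M$ and $|H'|\lesssim1/M^2$. Moreover $H$ tends to $\mathrm{p.v.}\,(a(y-y_*))^{-1}+i\pi a^{-1}\delta_{y_*}$ in the sense of distributions.

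Let $\chi$ be a fixed cutoff around $y_*$. We have $f-f(y_c)\cA(\chi H)=O(Me^{-\eta y})$. By Lemma \ref{lemA}, $Rf-f(y_c)\chi H=O(e^{-\eta y})$, and this difference converges pointwise by (i). The function
$(g-g(y_c))\chi H$ is also bounded. We conclude by dominated convergence.

\subsection{Proof of Lemma \ref{lemC}} \label{appC}

We are in regime (I). We write $X\prec X'$ if $X\lesssim\Lambda^CX'$ for some $C$. We put $c=c_r+ic_i$ and $\sigma=1/100$, so that $\iota=\sigma/12$.

{\it Step 1: rough bounds.} Let $\|\phi\|_\infty=1$ and $\rho=R(U''\phi)$, so that $\omega=\cP\rho$. By Lemma \ref{lemA}, $|\rho|\lesssim U'/M\lesssim\eps^{-1/3}$. Using $U$ as the variable of integration, we find
$\|\rho\|_{L^1}\lesssim\Lambda$, and $\|\rho\|_{L^1}\lesssim1/|c|$ if $|c|$ is large. Since $1\lesssim\|\rho\|_{L^1}/k$, we get $k\lesssim\Lambda$ and $|c|\lesssim1$.

Let $\varphi=G\rho$. As $\|G\Omega\|_\infty\lesssim d_0\lesssim\eps^{1/3}$, we have $|\phi-\varphi|\prec\eps^{1/3}$. Moreover
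$$
|\varphi'|\lesssim\Lambda,\qquad\Lambda^{-1}\lesssim\|\varphi\|_{L^2}^2\lesssim\Lambda .
$$
The function $\xi=(\Delta_k+K)\varphi=\rho+K\varphi$ vanishes at $0$, and
\beq \label{eqxi}
\cA\xi=-bK\varphi+Ke,\qquad|e|\prec\eps^{1/3},\qquad\|\xi\|_{L^1}\lesssim\Lambda .
\eeq

{\it Step 2: Arnold's multiplier.} We multiply (\ref{eqxi}) by $\bar\xi/K$ and take the imaginary part. The integrals converge, since $|\xi|\le C(\eps)K$. With $g=K^{-1/2}\xi$, we get
$$
c_i\Bigl(\int|g|^2+\mathcal Q\Bigr)+\eps\int|g'|^2+\Bigl(k^2-\frac{K'^2}{4K^2}\Bigr)|g|^2\prec\eps^{1/3},
$$
where
$$
\mathcal Q=-\int\varphi\bar\xi=\int|\varphi'|^2+(k^2-K)|\varphi|^2\ge-C\Lambda\sqrt\eps .
$$
By (H3), the coefficient of $|g|^2$ is bounded below by a positive constant outside a compact set. On that set $\eps\int|g|^2\prec\eps^{2/3}$. Hence, with $m=c_i+\eps$,
\beq \label{diss}
m\int\frac{|\xi|^2}K+\eps\int\frac{|\xi'|^2}K\prec\eps^{1/3}.
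\eeq

{\it Step 3: $c_i\le\eps^{3\sigma}$.} Otherwise (\ref{diss}) gives $\|\xi\|_{L^1}\prec\eps^{1/6-3\sigma/2}$. Since $\varphi=G(\xi-K\varphi)$, we have $|\varphi|\gtrsim1$ at some point of a fixed bounded set.
We test (\ref{eqxi}) with a bump of width $(C\Lambda)^{-1}$ at this point. This gives $|b|\prec\eps^{1/6-3\sigma/2}$, which contradicts $|b|\ge c_i$.

{\it Step 4: the tail.} We define $y_1<y_2$ by $U'(y_1)=m\eps^{-2\sigma}$ and $U'(y_2)=m\eps^{-\sigma}$. Then $y_2-y_1\asymp\Lambda$ and $y_2\lesssim\Lambda$. By (\ref{diss}),
\beq \label{tail}
\int_{y_1}^\infty(|\xi|+K)\prec\eps^\sigma .
\eeq
We set $y_c=0$ if $c_r\le0$, and $y_c=\infty$ if $c_r\ge U(\infty)$. In all cases $|U-c_r|\gtrsim U'\min(1,|y-y_c|)$.

{\it Step 5: the critical point.} We claim that $|b\varphi(y_c)|\prec\eps^{\sigma/3}$ if $y_c\le y_2+1$. Let $u=U'(y_c)$ and
$$
s=\max\bigl((\eps/u)^{1/3},c_i/u\bigr)\lesssim\eps^{\sigma/3}.
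$$
If $y_c\le s$, the claim follows from $\varphi(0)=0$. Otherwise let $\chi$ be supported in $|y-y_c|<s$, with $\int\chi=1$, $\int(U-c_r)\chi=0$ and $|\chi^{(j)}|\lesssim s^{-1-j}$. With $L^2$ norms taken on this interval,
$$
\Bigl|\int\chi\cA\xi\Bigr|\lesssim us\min\bigl(s^{1/2}\|\xi'\|,s^{-1/2}\|\xi\|\bigr)+\eps s^{-3/2}\|\xi'\|+(c_i+\eps k^2)s^{-1/2}\|\xi\| .
$$
By (\ref{diss}), $\|\xi'\|\prec\eps^{1/6}(u/\eps)^{1/2}$ and $\|\xi\|\prec\eps^{1/6}(u/m)^{1/2}$. By the choice of $s$, each of the three terms is $\prec u\eps^{1/6}$. Since $\int\chi K\varphi=(K\varphi)(y_c)+O(u\Lambda s)$, the claim follows from (\ref{eqxi}).

{\it Step 6: Howard's factorization.} Suppose that $|b|>\eps^{\sigma/12}$, and let $r=\eps^{\sigma/8}$. If $y_c\le y_2+1$, Step 5 gives $|\varphi|\prec r$ for $|y-y_c|\le2r$.

Let $\chi=\chi_1\chi_2$, where $\chi_1$ goes from $1$ to $0$ on $[y_1,y_2]$ at scale $\Lambda$. The cutoff $\chi_2$, at scale $r$, vanishes for $|y-y_c|\le r$ and equals $1$ for $|y-y_c|\ge2r$. We take $\chi_2=1$ if $y_c>y_2+1$.
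We test (\ref{eqxi}) with $\chi^2\bar\varphi/(U-c_r)$ and integrate the viscous term by parts once. On the support of $\chi$ we have $m\lesssim U'$. By (\ref{diss}), the terms containing $c_i\xi$, $\eps$ or $e$ are therefore $\prec\eps^{1/6}r^{-2}$. Thus
$$
\Bigl|\int\chi^2\xi\bar\varphi+b\int\frac{\chi^2K|\varphi|^2}{U-c_r}\Bigr|\prec r .
$$
By (\ref{tail}) and the smallness of $\varphi$ near $y_c$, we also have $\int(1-\chi^2)(|\xi\varphi|+K|\varphi|^2)\prec r$. We take real parts and use the definition of $\mathcal Q$ and the identity $K(U-c_r+\Re b)=-U''$. This gives
$$
\int|\varphi'|^2+k^2|\varphi|^2+\frac{U''}{U-c_r}\chi^2|\varphi|^2\prec r .
$$
On the other hand,
$$
\int\chi^2|\varphi'|^2-\chi\chi''|\varphi|^2+\frac{U''}{U-c_r}\chi^2|\varphi|^2=\int(U-c_r)^2\Bigl|\Bigl(\frac{\chi\varphi}{U-c_r}\Bigr)'\Bigr|^2\ge0,
$$
and $\int|\chi\chi''||\varphi|^2\lesssim\Lambda^{-2}\|\varphi\|_{L^2}^2+\Lambda^Cr$. Hence $\|\varphi\|_{L^2}^2\prec r$. This contradicts $\|\varphi\|_{L^2}^2\gtrsim\Lambda^{-1}$, and the lemma is proved.

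\end{document}
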